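# Zero-noise limits at a homogeneous singularity in any dimension: escape, bursts and trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Bafico–Baldi selection problem for hyperbolic homogeneous point singularities in every dimension. No gradient structure or radial repulsion is assumed, and in dimensions two and three the hypotheses hold for an open dense set of drifts. One explicit exponent decides between three behaviours. The limit escapes at once, or it stays at the singularity even when the ODE has escaping solutions, or it performs a Poisson sequence of deterministic loops and visits the singularity on a fractal set of times. For chaotic attractors, Brownian noise selects the SRB measure. The main tool is a shadowing lemma that controls Jacobians.

## 1. Introduction

Let $d\ge2$ and $-1<\gamma<1$. Let $b$ be smooth on $\mathbb R^d\setminus\{0\}$, with $b(0)=0$ and $b(\lambda x)=\lambda^\gamma b(x)$ for $\lambda>0$. Let $\sigma$ be an invertible matrix. The equation $\dot x=b(x)$, $x(0)=0$, may have many solutions, whereas
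$$dX^\varepsilon=b(X^\varepsilon)\,dt+\varepsilon\sigma\,dW,\qquad X^\varepsilon(0)=0 \tag{1}$$
is well posed [KR]. The selection problem asks whether $X^\varepsilon$ converges as $\varepsilon\to0$, and to what.

**Previous results.** Bafico and Baldi [BB] treated dimension one. There, for a homogeneous drift, the noise selects the solutions that leave the origin immediately, whenever such solutions exist. Kulik and Pilipenko [KP] point out the lack of comparable criteria in higher dimension. The closest known results are these.

- Pilipenko–Proske [PP1] and Kulik–Pilipenko [KP] treat singular hyperplanes, where the transversal motion is one-dimensional.
- Delarue–Maurelli [DM] prove escape, and locate its directions, for a class of gradient drifts whose potential has a nonnegative leading part.
- Pilipenko–Proske [PP2] prove convergence when the leading part of the drift is radial and repelling.
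- Drivas–Mailybaev [DrM] and Drivas–Mailybaev–Raibekas [DMR] relate selection to the flow induced on the sphere. In [DMR], a physical measure is selected under an assumption of convergence to equilibrium. Their regularization is not (1): its randomness acts only in a small ball, and it is assumed to send the solution into the basin of an expelling attractor.
- For rough drifts, selection can fail; see [GGS] and its references.

**What is new.** We treat (1) for drifts that may rotate, attract in some directions, repel in others, and have chaotic angular dynamics. We classify the limits and give a sharp threshold for trapping. To my knowledge, the bursting limit is new, as is the selection of SRB measures by the noise in (1). Power-law rare events near unstable orbits are known in other settings [HM, BCP].

We assume exact homogeneity and hyperbolicity. The lower-order terms and the non-hyperbolic angular flows allowed in [DM, PP2, DMR] are not covered.

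## 2. Results

Let $S=S^{d-1}$ and write $b(r\theta)=r^\gamma(a(\theta)\theta+v(\theta))$, with $v$ tangent to $S$. In the time $ds=r^{\gamma-1}dt$, the ODE becomes
$$\theta'=v(\theta),\qquad (\log r)'=a(\theta).$$
Let $\phi_s$ be the flow of $v$. For standard facts on hyperbolic flows see [FH].

**(H1)** The flow $\phi$ satisfies Axiom A and strong transversality, the conditions for structural stability. Its basic sets, equilibria included, are denoted $\Lambda_i$.

**(H2)** On each $\Lambda_i$, we have $\int a\,d\mu\neq0$ for every invariant probability measure $\mu$.

The sign of $\int a\,d\mu$ then depends only on $i$. Call $\Lambda_i$ *outgoing* if it is positive and *incoming* otherwise. Define
$$\kappa_i=\inf_{\mu\text{ on }\Lambda_i}\frac{\chi^+(\mu)-h(\mu)}{|\int a\,d\mu|},\qquad \kappa=\min\{\kappa_i:\Lambda_i\text{ outgoing}\}\in[0,\infty]. \tag{2}$$
Here $h$ is entropy and $\chi^+$ is the integrated sum of the positive Lyapunov exponents. By [BR], $\kappa_i=0$ exactly when $\Lambda_i$ is an attractor. For an equilibrium, $\kappa_i$ is the sum of the positive real parts of the eigenvalues of $\nabla v$, divided by $|a|$.

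If $\kappa\le1-\gamma$, call the outgoing sets with $\kappa_i=\kappa$ *dominant*. Otherwise no set is dominant.

**(H3)** No sequence of connecting orbits leads from one dominant set to another.

This is automatic if $\kappa=0$ or if there is at most one dominant set.

Put $G_i=\mathbb R$ if $\Lambda_i$ is an equilibrium. Otherwise let $G_i$ be the closed subgroup of $\mathbb R$ generated by the numbers $\oint a\,ds$ over closed orbits in $\Lambda_i$. Call $\Lambda_i$ *aperiodic* if $G_i=\mathbb R$.

A *trajectory from $\Lambda_i$* is a continuous path $w$ with $w(0)=0$ that is nonzero and solves the ODE on an interval $(0,\zeta)$, vanishes afterwards, and satisfies $w/|w|\to\Lambda_i$ as $t\downarrow0$. Here $0<\zeta\le\infty$. Set $\|w\|=\sup|w|$ and
$$D_\ell w(t)=e^{-\ell}w(e^{(1-\gamma)\ell}t),\qquad I_g(w)=\int_0^\zeta g(w)|w|^{\gamma-1}dt,\qquad \ell(\varepsilon)=\tfrac{2}{1+\gamma}\log\tfrac1\varepsilon .$$

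**Theorem 1.** Assume (H1)–(H3).

**Trapping.** If $\kappa\ge1-\gamma$, then $X^\varepsilon\to0$ in probability, locally uniformly in time.

If $\kappa<1-\gamma$, there is a continuous process $Y$ such that
$$E\Phi(X^\varepsilon)-E\Phi(D_{\ell(\varepsilon)}Y)\longrightarrow0 \tag{3}$$
for every bounded continuous $\Phi$ on $C([0,\infty),\mathbb R^d)$. It is built from a measure $\mathbf n=\sum\mathbf n_i$. The sum is over the dominant sets, and each $\mathbf n_i$ is nonzero and carried by trajectories from $\Lambda_i$.

**Escape.** If $\kappa=0$, then $Y$ has law $\mathbf n$. It leaves the origin immediately, never returns, and tends to infinity.

**Bursts.** If $0<\kappa<1-\gamma$, then $\mathbf n$ is carried by loops ($\zeta<\infty$), and $\mathbf n(\|w\|>r)\asymp r^{-\kappa}$. The process $Y$ runs, in the order of $u$ and without pauses, through the loops of a Poisson process of intensity $du\otimes\mathbf n$. Its zero set has Hausdorff dimension $\kappa/(1-\gamma)$.

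**Convergence.** We have $e^{\kappa\ell}(D_\ell)_*\mathbf n_i=\mathbf n_i$ for $\ell\in G_i$. Hence $X^\varepsilon\Rightarrow Y$ if all dominant sets are aperiodic.

**Universality.** If $\Lambda_i$ is aperiodic, then $\mathbf n_i$ is determined by
$$\mathbf n_i(I_g)=c_i\iint g(r\theta)\,r^{-\kappa-1}dr\,\mu_i(d\theta) \tag{4}$$
for $g$ supported in a cone around $\Lambda_i$. The measure $\mu_i$ depends only on $b$, and it is the SRB measure when $\kappa=0$. If there is a single dominant set and it is aperiodic, the limit does not depend on $\sigma$.

**Corollary 2.** For $d=2,3$, the theorem applies to an open dense set of drifts of degree $\gamma$, in the $C^\infty(S)$ topology.

*Proof.* Morse–Smale fields are open and dense on $S^1$ and $S^2$ [Pe]. Perturb $a$ near their finitely many equilibria and cycles so that its averages are nonzero and the positive $\kappa_i$ are distinct. These conditions are open. ∎

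**Corollary 3 (continuation after collapse).** Suppose $\kappa<1-\gamma$ and there is a single dominant set, which is aperiodic. Start (1) at $x\ne0$, with $x/|x|$ in the basin of an incoming attractor. Then $X^\varepsilon$ converges in law to the ODE solution up to its arrival at $0$, followed by $Y$.

**Example A.** In the plane, take $a=\cos\theta$ and $v=\lambda\sin\theta$ with $\lambda\neq0$. For every $\lambda$, the fastest solution from the origin runs along the positive axis. Here $\kappa=\max(\lambda,0)$.

- For $\lambda<0$, the noise selects that solution.
- For $0<\lambda<1-\gamma$, the limit consists of the loops $r=h|\sin\theta|^{1/\lambda}$, with intensity $h^{-1-\lambda}dh$ in each half-plane.
- For $\lambda\ge1-\gamma$, the limit is zero.

Section 8 proves Corollary 3 and shows that the oscillation permitted by (3) does occur.

## 3. The angular flow

Constants $c,C>0$ may change from line to line. If $\kappa>1-\gamma$, we replace $\kappa$ from now on by a number in $(1-\gamma,\kappa)$; no set is dominant.

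Call a basic set *secondary* if it is neither dominant nor an attractor. Secondary sets have $\kappa_i>0$, and outgoing secondary sets have $\kappa_i>\kappa$. If $\kappa>0$, all attractors are incoming.

By (H2), for large $T$ the function $\bar a=T^{-1}\int_0^Ta\circ\phi_s\,ds$ is positive on the outgoing sets and negative on the incoming sets. Define the *height* of $x=r\theta$ by
$$\rho(x)=\log r+u(\theta),\qquad u=T^{-1}\int_0^T(T-s)\,a\circ\phi_s\,ds .$$
Then $\rho'=\bar a(\theta)$ along the ODE.

Identify $\mathcal C=\mathbb R^d\setminus\{0\}$ with $\mathbb R\times S$ through $(\rho,\theta)$. Use the metric $|dx|/|x|$ and the volume $dx/|x|^d=d\rho\,d\theta$. Let $\Psi_s$ be the flow of $V=|x|^{1-\gamma}b$, and put $\Psi=\Psi_1$. This flow commutes with dilations.

Let $\psi_t$ be a smooth time change of $\phi$ with generator $v/|\bar a|$ near the basic sets. By Abramov's formula, $-\kappa_i$ is the pressure, for $\psi$ on $\Lambda_i$, of minus the unstable expansion rate.

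Call an open set *convex* if it contains every orbit segment whose endpoints it contains. Under (H1) there are no cycles among basic sets. Hence each $\Lambda_i$ has arbitrarily small convex neighbourhoods, namely $\phi_{[0,\infty)}O\cap\phi_{(-\infty,0]}O$ for small open $O\supset\Lambda_i$.

**Lemma 4.** Let $N_i'$ be a sufficiently small convex neighbourhood of $\Lambda_i$.

(a) For each neighbourhood $O\subset N'_i$ of $\Lambda_i$, we have $\operatorname{vol}\{\theta:\psi_{[0,t]}\theta\subset O\}\asymp e^{-\kappa_it}$.

(b) For $f,g\in C_c(N_i')$, the quantity $e^{\kappa_it}\int f\,(g\circ\psi_t)\,d\theta$ converges as $t\to\infty$ in any coset of $G_i$. If $G_i=\mathbb R$, the limit is $\nu_i^-(f)\nu_i(g)$ for two nonzero Radon measures $\nu_i^-,\nu_i$.

*Proof.* Suppose first that $\Lambda_i$ is not an equilibrium. We use two known results. The sums below run over closed orbits in $\Lambda_i$, with period $T$, primitive period $T^\sharp$, linearized return map $P$ and unstable Jacobian $J^u$.

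1. [DG1, Theorems 1, 2, 4; DG2]. After a change of the vector field away from $\Lambda_i$, there is an isolating neighbourhood $\mathcal U$ that orbits do not re-enter, with the following property. The Laplace transform of $\int f\,(g\circ\psi_t)$, as a bilinear form on $C_c^\infty(\mathcal U)$, continues meromorphically to $\mathbb C$. So does $F(z)=\sum T^\sharp e^{-zT}/|\det(I-P)|$. They have the same poles, and the rank of the spectral projector at a pole is the residue of $F$. In particular, residue one gives a simple pole with a residue of rank one.

2. [PaP, Chapters 6, 9; Po]. The series $\sum T^\sharp e^{-zT}/J^u$ converges for $\operatorname{Re}z>-\kappa_i$ and continues meromorphically across the boundary line. Its poles on that line are the points $-\kappa_i+\mathrm i\xi$ with $\xi G_i\subset2\pi\mathbb Z$. They are simple, with residue one. (For a single closed orbit this is a geometric series.)

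Since $|\det(I-P)|=J^u(1+O(e^{-cT}))$, statement 2 also holds for $F$.

Put $k_{f,g}(t)=e^{\kappa_it}\int f\,(g\circ\psi_t)$. If $f,g\ge0$, then $k_{f,g}\geq 0$, and its Laplace transform converges for $\operatorname{Re}z>0$ by Landau's theorem. It has at most a simple pole at $0$. Testing against a Fejér kernel of small spectrum, as in the Wiener–Ikehara theorem, gives $\sup_t\int_t^{t+1}k_{f,g}<\infty$.

For general smooth $f,g$, the function $k_{f,g}$ and each of its derivatives are dominated by such nonnegative functions. They are therefore all bounded. In particular, the residues of the Laplace transform at the points $\mathrm i\xi$ are $O(|\xi|^{-2})$, and we can subtract from $k_{f,g}$ the Fourier series with these coefficients.

The remainder is bounded and uniformly continuous, and its Laplace transform continues holomorphically across the imaginary axis. By Ingham's theorem [Ko], it tends to zero.

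Orbit segments in $\mathcal U$ with endpoints close to $\Lambda_i$ stay close to $\Lambda_i$, so the change of vector field has no effect when $N'_i$ is small. We obtain the upper bound in (a), and then (b) by uniform approximation. The two factors in (b) are measures by positivity.

For the lower bound, choose $f,g\in C_c^\infty(\mathcal U)$ for which the Fourier series is nonzero. For a fixed $t_1$, every orbit that stays in $\mathcal U$ during $[0,t+2t_1]$ stays in $O$ during $[t_1,t+t_1]$. This gives the bound on a set of times with bounded gaps, and monotonicity gives it for all $t$.

For an equilibrium, apply the above to the product of $\psi$ with a circle rotation, using test functions independent of the circle. Periods $1$ and $\sqrt2$ together show that the limit in (b) is constant. ∎

A *$\delta$-pseudo-orbit* is a finite or forward infinite sequence $x_k=(\rho_k,\theta_k)$ with $\operatorname{dist}(x_{k+1},\Psi x_k)<\delta$.

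Fix sets $N'_i$ as in Lemma 4, with disjoint closures on which $\bar a\ne0$. By (H3), two dominant sets can be placed in either order in a filtration of $\phi$. So we may also require that, for small $\delta$, no $\delta$-pseudo-orbit visits $N'_i$ and $N'_j$ for two different dominant sets. Fix open sets $N_i\supset\Lambda_i$ with $\phi_{[-1,1]}\overline{N_i}\subset N'_i$.

A *sojourn* near $\Lambda_i$ is a maximal interval of at least $K_0$ indices with $\theta_k\in N_i$.

**Lemma 5.** There are $\delta_0,K_0,K$ such that every $\delta_0$-pseudo-orbit has these properties.

(a) It has at most one sojourn near each basic set, and at most one near dominant sets. A sojourn near an attractor lasts to the end of the sequence.

(b) At most $K$ indices lie outside sojourns.

(c) During a sojourn, the height changes at each step by an amount between $c$ and $C$, upwards for an outgoing set and downwards for an incoming set.

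(d) Each shell $\{|\rho-h|\le1\}$ contains at most $C$ terms of the sequence.

*Proof.* Take a continuous Lyapunov function $L$ that is constant on each basic set and strictly decreasing along all other orbits. Choose $\eta>0$ with $L\circ\phi_1\le L-5\eta$ outside $\bigcup N_i$.

Choose finitely many levels, spaced by less than $\eta$, that span the range of $L$ and avoid the values $L(\Lambda_i)$. For small $\delta_0$, pseudo-orbits cannot leave the corresponding sublevel sets. Thus $L(\theta_l)\le L(\theta_k)+\eta$ for $k\le l$. Moreover $L(\theta_l)\le L(\theta_k)-2\eta$ if some $\theta_j$ with $k\le j<l$ lies outside $\bigcup N_i$.

The number of such indices $j$ is therefore bounded. Consecutive points cannot lie in different sets $N_i$, so (b) follows.

For large $K_0$ and small $\delta_0$, compactness shows that each sojourn passes as close to $\Lambda_i$ as we wish. We may require that $|L-L(\Lambda_i)|<\eta$ there, which excludes a second sojourn. For an attractor, we may require that it enters a trapping neighbourhood inside $N_i$. This proves (a).

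Part (c) follows from $\rho'=\bar a$, and (d) follows from (a)–(c). ∎

## 4. Shadowing with control of the Jacobian

Ordinary shadowing says nothing about the probabilities of rare events. The following lemma does. For a map $e:\mathcal C\to\mathbb R^d$, write $\|e\|_{j,x}=\sum_{i\le j}|x|^{i-1}|\nabla^ie(x)|$.

**Lemma 6.** There are $\delta_1,C>0$, independent of $n$, with the following property. Let $f^0_k,f^1_k$, $0\le k<n$, be $C^2$ maps. Put $f^t_k=(1-t)f^0_k+tf^1_k$, and let $x^t_k(x)$ be the orbit of $x$ under $(f_k^t)$. Suppose that along every such orbit, for every $t\in[0,1]$,
$$\sum_k\|f^t_k-\Psi\|_{2,x^t_k}\le\delta_1,\qquad \sum_k\|f^1_k-f^0_k\|_{1,x^t_k}\le\Delta .$$
Then there is a $C^1$ diffeomorphism $H$ of $\mathcal C$ such that
$$|\log\operatorname{Jac}H|\le C\Delta,\qquad \operatorname{dist}\big(x^1_k(Hx),x^0_k(x)\big)\le C\Delta\quad(0\le k\le n).$$

The proof combines Moser's deformation method [Mo] with a linear form of transversality in the spirit of Mañé [Ma].

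*Proof. Step 1: a right inverse.* Let $U(x)$ be the $d\times2$ matrix with columns $x$ and $V(x)$. Then $\nabla\Psi(x)U(x)=U(\Psi x)$.

For a pseudo-orbit $\mathbf x=(x_0,\dots,x_n)$, vectors $\eta_0,\dots,\eta_n\in\mathbb R^d$ and $s_0,\dots,s_{n-1}\in\mathbb R^2$, define
$$\mathsf B(\eta,s)_k=\eta_{k+1}-\nabla\Psi(x_k)\eta_k+U(x_{k+1})s_k,\qquad 0\le k<n.$$
Vectors based at $x_k$ are normalized by $|x_k|$, and the $k$-th component of $\mathsf B$ is based at $x_{k+1}$. All norms and adjoints refer to this normalization.

The adjoint acts on covectors $p_1,\dots,p_n$, extended by zero. Its components are $p_k-\nabla\Psi(x_k)^Tp_{k+1}$ and $U(x_k)^Tp_k$. We claim that, for $\delta$-pseudo-orbits with $\delta$ small,
$$\|p\|_\infty\le C\|\mathsf B^*p\|_\infty . \tag{5}$$

Suppose not. Extend the pseudo-orbits in both directions by true orbits, shift the index to a maximum of $|p_k|$, dilate, and pass to a limit. We obtain a full orbit with a bounded nonzero invariant covector that annihilates $x$ and $V$.

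This covector descends to a bounded invariant covector on $S$ that annihilates $v$. It also annihilates every vector that contracts in forward or in backward time. By strong transversality, these vectors and $v$ span the tangent space. This contradiction proves (5).

Apply (5) to $e^{-c|k-j|}p_k$, with $c$ small enough to absorb the commutator. This gives
$$|p_j|\le C\max_ke^{-c|k-j|}|(\mathsf B^*p)_k|,$$
and hence $\|p\|_2\le C\|\mathsf B^*p\|_2$. So the block tridiagonal matrix $\mathsf B\mathsf B^*$ has spectrum in a fixed interval $[c,C]$. The Neumann series shows that the entries of its inverse decay exponentially away from the diagonal. In particular, the inverse is bounded on $\ell^1$.

Write $\partial_j=|x_j|\,\partial/\partial x_j$. Call a matrix function $M(\mathbf x)$ *tame* if, uniformly in $n$,
$$\|Mq\|_1+\sum_j\|(\partial_jM)q\|_1\le C\|q\|_1 .$$
Products of tame matrices are tame. So is the inverse of a tame matrix, provided it is bounded on $\ell^1$. The matrices $\mathsf B$ and $\mathsf B^*$ are tame, because they are banded and each entry depends only on adjacent points. Hence the right inverse $\mathsf G=\mathsf B^*(\mathsf B\mathsf B^*)^{-1}$ is tame.

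*Step 2: the deformation.* Drop $t$ from the notation, and put $e_k=f_k-\Psi$ and $w_k=(f^1_k-f^0_k)(x_k)$. We let $\mathbf x$ vary freely in a neighbourhood of the set of orbits of $(f_k)$.

Given a sequence $q$, set
$$(\eta,s)=\mathsf Gq,\qquad \tau_k=\sum_{j<k}s_j,\qquad \Xi_k=\eta_k+U(x_k)\tau_k,$$
$$(\mathsf Eq)_k=[U(f_kx_k)-U(\Psi x_k)]\tau_k-\nabla e_k(x_k)\Xi_k .$$
We have $\sup_k(|\tau_k|+|\Xi_k|)\le C\|\mathsf Gq\|_1$. The coefficients of $\tau_k$ and $\eta_k$ in $(\mathsf Eq)_k$ depend only on $x_k$. They and their first derivatives are $O(\|e_k\|_{2,x_k})$. Thus $\mathsf E$ is tame with constant $C\delta_1$, which we make less than $1/2$.

Now choose $q=(I+\mathsf E)^{-1}w$. Then $(\eta,s)$ is a function of $\mathbf x$, and on the set of orbits
$$\|(\eta,s)\|_1+\sum_j\|\partial_j(\eta,s)\|_1\le C\Delta,\qquad \sup_k|\Xi_k|\le C\Delta. \tag{6}$$

Put $\Gamma_k=x_{k+1}-f_k(x_k)$. Using $\mathsf B\mathsf G=I$ and the invariance of $U$, we find
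$$(\partial_t+\Xi)\Gamma_k=\Xi_{k+1}-\nabla f_k\,\Xi_k-w_k=[U(f_kx_k+\Gamma_k)-U(f_kx_k)]\tau_k. \tag{7}$$
So $\partial_t+\Xi$ is tangent to the set of orbits $\{\Gamma=0\}$.

Let $\xi^t(x)$ be $\Xi_0$ evaluated on the orbit of $x$. This vector field is $C^1$ and bounded in a complete metric, so it generates diffeomorphisms $H^t$. By (7), $\frac d{dt}x^t_k(H^tx)=\Xi_k$. The distance bound for $H=H^1$ follows from (6).

*Step 3: the Jacobian.* The change of variables $(t,\mathbf x)\mapsto(t,x_0,\Gamma_0,\dots,\Gamma_{n-1})$ is triangular with determinant one. It therefore preserves Euclidean divergence. On $\{\Gamma=0\}$, formula (7) gives
$$\sum_{k=0}^n\operatorname{div}_{x_k}\Xi_k=\operatorname{div}\xi^t+\sum_{k=0}^{n-1}(\operatorname{div}U)(x_{k+1})\cdot\tau_k .$$
Expand $\Xi_k$, and use $\tau_0=0$ and $\tau_{k+1}-\tau_k=s_k$:
$$\operatorname{div}\xi^t=\sum_k\operatorname{tr}\Big(\frac{\partial\eta_k}{\partial x_k}+U(x_k)\frac{\partial\tau_k}{\partial x_k}\Big)+\sum_k(\operatorname{div}U)(x_{k+1})\cdot s_k .$$
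Since $|\partial_k\tau_k|\le\|\partial_ks\|_1$, the right side is $O(\Delta)$ by (6). Liouville's formula bounds the Euclidean Jacobian. The weight $|x|^{-d}$ changes its logarithm by $O(\Delta)$. ∎

## 5. Orbits under decaying perturbations

Put $\beta=(1+\gamma)/8$. Call a sequence $(f_k)_{k\geq0}$ of $C^2$ maps *admissible* if
$$\|f_k-\Psi\|_{2,x}\le\delta e^{-\beta|\rho(x)|}\quad\text{for all }k,x.$$
Here $\delta$ is fixed, and so small that the arguments below also apply after a fixed cutoff multiplies it by a constant.

Admissible maps are uniformly $C^1$-close to $\Psi$, so they are diffeomorphisms of $\mathcal C$. By Lemma 5(d), the errors along any orbit sum to at most $C\delta$. Thus Lemma 6 applies for every $n$.

Let $x_k$ be the orbit of $x$. Let $\mathcal S(x)$ be the total length of its sojourns near secondary sets.

**Proposition 7.** The following hold uniformly over admissible sequences.

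(a) Almost every orbit ends in a sojourn near an attractor.

(b) For all $h,\ell$ and $A\ge0$,
$$\operatorname{vol}\{x:|\rho(x)-h|\le1,\ \sup_k\rho_k\ge\ell,\ \mathcal S\ge A\}\le Ce^{-\kappa(\ell-h)-cA}.$$

(c) For each dominant $\Lambda_i$, there is a compact $Q_i$ with $\phi_{[0,1]}Q_i\subset N_i$ and the following property. For $\ell\ge h$, the points with $|\rho(x)-h|\le2$ whose angles $\theta_k$ stay in $Q_i$ until the height exceeds $\ell$ have volume at least $ce^{-\kappa(\ell-h)}$.

*Proof.* Fix disjoint index intervals $[k_r,k_r+n_r]$, distinct basic sets $\Lambda_{i_r}$, and integers $h_r\geq0$. Let $\mathcal A$ be the set of $x$ in the shell $\{|\rho-h|\le1\}$ such that, for every $r$, the orbit has $\theta_k\in N_{i_r}$ on the $r$-th interval and an absolute height change there with integer part $h_r$. We claim that
$$\operatorname{vol}\mathcal A\le C\prod_r v_{i_r}(n_r,h_r), \tag{8}$$
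where
$$v_i(n,h')=\operatorname{vol}\Big\{\theta:\phi_{[0,n]}\theta\subset N'_i,\ \Big|\int_0^n|\bar a(\phi_s\theta)|\,ds-h'\Big|\le2\Big\}.$$

Compare $(f_k)$ with the sequence that equals $\Psi$ except at the steps $k_r-1\ge0$, where it equals $\Psi+\delta|\Psi|u_r$. The $u_r$ are independent and uniform in the unit ball. There are boundedly many such kicks, so Lemma 6 applies with $\Delta\le C\delta$.

For each value of $(u_r)$, it maps $\mathcal A$, with bounded distortion of volume, to points in a slightly larger shell whose kicked orbit lies at each time $k_r$ in the set defining $v_{i_r}(n_r,h_r)$. The kicked angle at time $k_r$ has bounded conditional density given the past. Averaging over the kicks proves (8).

Each $\theta$ is counted in $v_i(n,h')$ for boundedly many $n$. Lemma 4(a) therefore gives
$$\sum_nv_i(n,h')\le Ce^{-\kappa_ih'}. \tag{9}$$
Apply (8) and (9) to long initial parts of an infinite sojourn near a set with $\kappa_i>0$. Such sojourns occur on a null set, which proves (a).

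For (b), list all the sojourns near non-attractors. Their order and the gaps between them have boundedly many possibilities. So the volume with prescribed height changes $h_r$ is at most $C\prod e^{-\kappa_{i_r}h_r}$. The condition $\mathcal S\ge A$ forces the secondary $h_r$ to sum to at least $cA-C$. This proves (b) when $\kappa=0$.

When $\kappa>0$, reaching height $\ell$ also requires
$$h_*\ge\ell-h-C-\sum_{\text{outgoing secondary}}h_r,$$
where $h_*$ is the height gained in the dominant sojourn, or $0$ if there is none. Summing over $h_*$ leaves $Ce^{-\kappa(\ell-h)}\prod_{\text{secondary}}e^{-\kappa_r'h_r}$. Here $\kappa'_r=\kappa_{i_r}-\kappa>0$ for outgoing sets, and $\kappa'_r=\kappa_{i_r}>0$ for incoming sets. Summing over the remaining $h_r$ proves (b).

For the sequence $f_k=\Psi$, (c) follows from the lower bound in Lemma 4(a), with $O$ a small neighbourhood. Lemma 6 transfers it to any admissible sequence, with $Q_i$ slightly larger than $O$. ∎

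Fix a dominant set $\Lambda_i$ and $0\le g\in C_c(\mathbb R\times N_i)$. Put
$$g_\ell(x)=g(e^{-\ell}x),\qquad \tilde g_\ell=\int_0^1g_\ell\circ\Psi_s\,ds,\qquad m_i=e^{-\kappa\rho}d\rho\;\frac{\nu_i(d\theta)}{\bar a(\theta)} ,$$
where $m_i$ is defined only when $\Lambda_i$ is aperiodic. The sum $\sum_k\tilde g_\ell(x_k)$ is uniformly bounded by Lemma 5(d). It vanishes unless the orbit reaches height $\ell-C$.

Suppose that $x$ lies in a fixed compact set, $\mathcal S(x)\le A$, and $\tilde g_\ell(x_k)\ne0$. Then $\theta_k\in N'_i$. By Lemma 5, all but $A+K$ of the indices $j\le k$ belong to the sojourn near $\Lambda_i$. In particular,
$$\rho_j\ge cj-C_A\qquad(0\le j\le k). \tag{10}$$

**Proposition 8.** For every admissible sequence and every $0\le\varphi\in C_c(\mathcal C)$, the quantity
$$e^{\kappa\ell}\int\varphi(x)\sum_k\tilde g_\ell(x_k)\,d\mathrm{vol}(x) \tag{11}$$
converges as $\ell\to\infty$ in $G_i$. If $G_i=\mathbb R$, the limit is $m_i(g)$ times a constant independent of $g$.

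*Proof.* Cut off $f_k-\Psi$ smoothly between heights $M$ and $M+1$, so that the new maps equal $\Psi$ above $M+1$. Lemma 6 compares the two sequences with $\Delta\le Ce^{-\beta M}$.

Change variables by $H$ in (11), with the sum truncated at $n$. By uniform continuity and Lemma 5(d), the two integrands differ by $o(1)$ as $M\to\infty$, uniformly in $n$ and $\ell$. By Proposition 7(b), both vanish outside a set of volume $Ce^{-\kappa\ell}$. So the cutoff changes (11) by $o(1)$ uniformly in $\ell$. We may therefore assume that $f_k=\Psi$ above height $M+1$.

Fix $A$. Let $0\le\vartheta\le1$ be continuous, supported in $(M+1,\infty)\times N'_i$, and equal to one on $[M+2,\infty)\times N_i$. For a large fixed $m$ and all large $\ell$, we claim that
$$\sum_k\tilde g_\ell(x_k)\ \ge\ \vartheta(x_m)\int_0^\infty g_\ell(\Psi_sx_m)\,ds,$$
with equality when $\mathcal S\le A$.

Indeed, an orbit segment that contributes to the right side stays in $N'_i$ by convexity. Its height increases, so it is unperturbed and also contributes to the left side. Conversely, if $\mathcal S\le A$ and $\tilde g_\ell(x_k)\neq0$, then $m$ belongs to the sojourn near $\Lambda_i$. By (10), $\vartheta(x_m)=1$ and the steps from $m$ to $k$ are unperturbed.

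By Proposition 7(b), using the right side in (11) costs at most $Ce^{-cA}$. Let $F\in C_c(\mathbb R\times N'_i)$ be $\vartheta$ times the density of the image of $\varphi\,d\mathrm{vol}$ under $x\mapsto x_m$. Using height as time, the new expression equals
$$e^{\kappa\ell}\iiint F(\rho,\theta)\,(g/\bar a)(\rho',\psi_{\ell+\rho'-\rho}\theta)\,d\theta\,d\rho\,d\rho' .$$
By Lemma 4 and dominated convergence, it has a limit of the required form. Now let $A\to\infty$. ∎

## 6. Cutting the diffusion into runs

Let $X$ solve (1) with $\varepsilon=1$. By Brownian scaling, $X^\varepsilon$ has the law of $D_{\ell(\varepsilon)}X$. We allow $X$ to start anywhere.

Choose a smooth positive function $\mathfrak c$ equal to $|x|^{1-\gamma}$ for $|x|\ge1$. The time change $dt=\mathfrak c\,ds$ turns $X$ into a solution of
$$dZ=(\mathfrak cb)(Z)\,ds+\sqrt{\mathfrak c(Z)}\,\sigma\,dB .$$
Below, $\mathcal W(y)$ denotes any bound of the form $C(1+|y|)^{q}$. We use three standard facts about one unit of time, starting from $y$.

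- For every $q\geq 1$, $E_y\sup_{s\le1}(1+|Z_s|)^q\le C_q(1+|y|)^q$. This follows from Itô's formula, applied to a function that is constant near $0$.
- The transition density $p(y,x)$ is continuous in $x\in\mathcal C$, and is bounded below on compact subsets of $\mathbb R^d\times\mathcal C$. For bounded $y$, these densities are uniformly integrable. This follows from Girsanov's theorem near $0$ and smooth parabolic theory elsewhere.
- For every $q$, $p(y,x)\le\mathcal W(y)|x|^{-q}$ when $|x|\ge2$. Indeed, interior parabolic estimates bound $p(y,x)$ by a fixed power of $|x|$ times $\sup_{s\le1}P_y(|Z_s|\ge|x|/2)$.

**Good steps.** Smooth the drift inside the unit ball, and let $F_{k,s}$ be the resulting stochastic flow on $[k,k+s]$. Let $\mathcal O_{k,j}$ be the event that
$$\|F_{k,s}-\Psi_s\|_{2,x}\le e^{-2\beta j}\quad\text{for all }s\le1\text{ and }|\rho(x)-j|\le3.$$

After dilation by $e^{-j}$, the noise has size $e^{-4\beta j}$. Localize the coefficients to a fixed annulus. The moment estimates for stochastic flows and their derivatives [Ku], with Sobolev embedding, show that the $C^2$ error of the localized flow is $O(e^{-4\beta j})$ in every $L^q$. Hence
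$$P(\mathcal O_{k,j}^c)\le C_qe^{-qj}\quad\text{for every }q. \tag{12}$$

Fix a large $j_0$ and a smooth partition of unity $\varpi(\rho-j)$, $j\in\mathbb Z$, with $\varpi$ supported in $(-1,1)$. Let $J_k$ be the set of $j\ge j_0$ for which $\mathcal O_{k,j}$ holds. Define
$$\chi_k=\sum_{j\in J_k}\varpi(\rho-j),\qquad f_k=\Psi+(F_{k,1}-\Psi)\sum_{\operatorname{dist}(j,J_k)\le1}\varpi(\rho-j).$$
For large $j_0$, the sequence $(f_k)$ is always admissible.

Using independent uniform random variables, declare step $k$ *good* with probability $\chi_k(Z_k)$, and *bad* otherwise. On a good step,
$$Z_{k+1}=f_k(Z_k),\qquad \sup_{s\le1}\operatorname{dist}(Z_{k+s},\Psi_sZ_k)\le Ce^{-2\beta\rho(Z_k)}. \tag{13}$$
By (12), a step from $x$ is bad with probability at most $C_q(1+|x|)^{-q}$.

**Runs.** A *run* consists of one untested step, followed by all steps up to and including the first bad one. The next run starts where the previous one ends. The starting points $y_0,y_1,\dots$ form a Markov chain, which stops if a run is infinite.

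Index a run from $y$ so that $Z_{-1}=y$, and let $\tau\in[0,\infty]$ be its bad step. Then $x_0=Z_0$ has density $p(y,\cdot)$ and is independent of $(f_k,\chi_k)_{k\ge0}$. Also $Z_k=x_k$ for $k\le\tau$, where $x_k$ is the orbit of $x_0$ under $(f_k)$.

Let $R$ be the run in the original time $t$, with duration $\zeta(R)$ and law $\mathbf P^y$.

By Cauchy–Schwarz, the conditional expectation of $1_{\{k\text{ bad}\}}\sup_{s\le1}|Z_{k+s}|^q$, given the past at time $k$, is at most $C_q(1+|Z_k|)^{-1}$. Summing over $k\le\tau$ with Lemma 5(d) gives
$$\sup_yE_y\Big[\sup_{s\le1}|Z_{\tau+s}|^q;\ \tau<\infty\Big]<\infty\quad\text{for every }q. \tag{14}$$

Let $M_R$ be the maximum of $|Z|$ over the untested and bad steps. Then
$$P_y(M_R>e^{\ell/2})\le\mathcal W(y)e^{-(\kappa+1)\ell}. \tag{15}$$
Sum Proposition 7(b) over shells, using the decay of $p$. For $\ell\ge0$ this gives
$$P_y(\|R\|>e^\ell,\ \mathcal S\ge A)\le\mathcal W(y)e^{-\kappa\ell}(e^{-cA}+e^{-\ell}). \tag{16}$$
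Lemma 5(d) also gives
$$c\le\zeta(R)\le C(1+\|R\|)^{1-\gamma}. \tag{17}$$

For a lower bound, choose $h$ so large that, with probability at least $1/2$, we have $\chi_k=1$ on $\{\rho\ge h-2+ck\}$ for every $k\ge0$. This is possible by (12). For a dominant $\Lambda_i$, Proposition 7(c) then gives
$$P_y(\text{good steps pass height }\ell\text{ with all }\theta_k\in Q_i)\ge c(y)e^{-\kappa\ell}, \tag{18}$$
where $c(y)$ is bounded below on compact sets.

**Lemma 9.** For each dominant $\Lambda_i$ and each $y$, there is a nonzero Radon measure $m^y_i$ on $\mathbb R\times N_i$ such that
$$e^{\kappa\ell}E_yI_g(D_\ell R)\to m^y_i(g)\qquad(\ell\to\infty\text{ in }G_i)$$
for all $g\in C_c(\mathbb R\times N_i)$. If $G_i=\mathbb R$, it is a multiple of $m_i$.

*Proof.* Take $g\ge0$. For large $\ell$, $I_g(D_\ell R)$ is the integral of $g_\ell(Z_s)\,ds$ over the run. By (13), (15) and (16), its expectation is
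$$E\int p(y,x)\sum_k\tilde g_\ell(x_k)\prod_{j\le k}\chi_j(x_j)\,d\mathrm{vol}(x)+o(e^{-\kappa\ell}).$$
The factor $\chi_0$ vanishes near the origin, and $p$ decays rapidly. By Proposition 7(b), we may insert a compactly supported continuous cutoff in $x$. The error is an arbitrarily small multiple of $e^{-\kappa\ell}$.

Fix $A$. By (12) and Borel–Cantelli, there is almost surely an $m$ such that $\chi_j=1$ on $\{\rho\ge cj-C_A\}$ for all $j>m$. By (10) and Proposition 7(b), stopping the product at $m$ costs at most $Ce^{-cA-\kappa\ell}$ for large $\ell$.

The stopped product is continuous in $x$, so Proposition 8 applies to each realization of the maps. Let $A\to\infty$. Then take expectations by bounded convergence, which Proposition 7(b) justifies. The limit is nonzero by (18). ∎

We now pass from occupation measures to paths. Regard a run as a pair $(w,\zeta)$, with $w$ constant after $\zeta$. Use locally uniform convergence of $w$, together with convergence of $\zeta$ in $[0,\infty]$. For measures on paths, convergence will mean weak convergence of the restrictions to $\{\|w\|>r\}$, for all but countably many $r>0$.

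Put $\mathcal R_\ell=e^{\kappa\ell}(D_\ell)_*$. Call a sequence $\ell_n\to\infty$ *phased* if, for each dominant $i$, it converges in $\mathbb R/G_i$ to some $\ell^i$. Every sequence tending to infinity has a phased subsequence.

**Proposition 10.** Let $\kappa\le1-\gamma$. There are nonzero measures $\mathbf n_i^y$, carried by trajectories from $\Lambda_i$ and invariant under $\mathcal R_\ell$ for $\ell\in G_i$, such that along phased sequences
$$\mathcal R_{\ell_n}\mathbf P^y\to\sum_i\mathcal R_{\ell^i}\mathbf n^y_i .$$
They are determined by $\mathbf n^y_i(I_g)=m^y_i(g)$. If $\kappa=0$, the trajectories tend to infinity. If $\kappa>0$, they are loops with $\zeta\asymp\|w\|^{1-\gamma}$.

*Proof.* Fix $r>0$ and consider runs with $\|R\|>re^\ell$. Keep only those with $M_R\le e^{\ell/2}$ and $\mathcal S\le A$. If $\kappa>0$, also require $\|R\|\le e^{\ell+A}$. By (15) and (16), the discarded $\mathcal R_\ell\mathbf P^y$-mass tends to zero when $\ell\to\infty$ and then $A\to\infty$.

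Suppose $\kappa>0$. By Lemma 5, a kept run has four parts:

1. boundedly many steps below height $\ell/2+C_A$;
2. a dominant sojourn, which climbs at a linear rate to height $\ell+O(1)$;
3. boundedly many further steps;
4. a sojourn near an incoming attractor, which descends at a linear rate below $\ell/2+C$, followed by the bad step.

Take any sequence of kept runs with $\ell\to\infty$. Centre the time $s$ at the end of the dominant sojourn, and dilate by $e^{-\ell}$. By (13), a subsequence converges on bounded $s$-intervals to an orbit of $\Psi_s$. Its backward angular orbit eventually stays in one set $\overline{N_i}$, and so tends to $\Lambda_i$.

Outside $|s|\le T$, the rescaled size and the rescaled duration are at most $Ce^{-cT}+o(1)$, where $C$ depends on $A$ and $r$. Thus $D_\ell R$ converges along the subsequence to a loop from $\Lambda_i$, and $\|\cdot\|$ and every $I_g$ converge too. The bound $\zeta\le C\|w\|^{1-\gamma}$ follows from (17). The reverse bound follows from $\big|\frac d{dt}|w|^{1-\gamma}\big|\le C$.

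If $\kappa=0$, the dominant sojourn never ends, so a kept run is infinite. Centring at the crossing of height $\ell$ gives the same compactness, with limits that tend to infinity.

Consequently, every sequence $\mathcal R_{\ell_n}\mathbf P^y$ has a convergent subsequence. Its limit is a sum $\sum\mathbf m_i$, with $\mathbf m_i$ carried by trajectories from the dominant set $\Lambda_i$.

The functionals $I_g$ are uniformly bounded on runs, and trajectories from other dominant sets avoid $\mathbb R\times N_i$. Along a phased sequence, Lemma 9 therefore gives
$$\mathbf m_i(I_g)=e^{\kappa\ell^i}m^y_i(g_{\ell^i}),\qquad g\in C_c(\mathbb R\times N_i).$$

This occupation measure, which we call $m$, determines $\mathbf m_i$. To see this, choose an $m$-integrable $g>0$ on $\mathbb R\times N_i$, extended by zero. Let $w_x$ be the unique trajectory through $x$. Fubini's theorem gives
$$\mathbf m_i(\Phi)=\int\frac{g(x)\Phi(w_x)}{I_g(w_x)}\,m(dx).$$
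Define $\mathbf n^y_i$ as the limit $\mathbf m_i$ obtained from a sequence in $G_i$. The remaining claims follow from this uniqueness. ∎

## 7. Proof of Theorem 1

Let $R_j$ be the run that starts at $y_j$. It suffices to argue along phased sequences, and we drop the index $n$.

**The case $\kappa>1-\gamma$.** By (17), at most $1+CTe^{(1-\gamma)\ell}$ runs start before time $Te^{(1-\gamma)\ell}$. By (14) and (16), each exceeds $re^\ell$ with probability at most $Cr^{-\kappa}e^{-\kappa\ell}$. A union bound gives $D_\ell X\to0$.

**The case $\kappa=0$.** By (14) and (18), the probability that one of the next two runs is infinite is bounded below, uniformly in the starting point. So there is almost surely a last run, with index $j_*$.

By Proposition 10, the law of $D_\ell R$ restricted to $\{\tau=\infty\}$ converges weakly to $\sum_i\mathcal R_{\ell^i}\mathbf n_i^y$. This measure has mass $P_y(\tau=\infty)$. Put
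$$\mathbf n_i=E\sum_{j\le j_*}\mathbf n^{y_j}_i .$$
Then $\mathbf n=\sum\mathbf n_i$ has mass one. The finite part of the path before the last run disappears under $D_\ell$. By the Markov property and dominated convergence, the law of $D_\ell X$ tends to $\sum\mathcal R_{\ell^i}\mathbf n_i$. The law of $D_\ell Y$ has the same limit, which proves (3).

**The case $0<\kappa\le1-\gamma$.** All attractors are incoming, so all runs are finite by Proposition 7(a).

The chain $(y_j)$ satisfies Doeblin's condition in two steps. Indeed, by (14) it enters a fixed ball with probability at least $1/2$. From that ball, the untested step reaches $\{1/2<|x|<1\}$ with probability bounded below. The next step is then bad, and its density is bounded below on that annulus.

Thus $(y_j)$ is uniformly ergodic. By (14), its invariant law $\pi$ has all moments. Put
$$\mathbf n_i=\int\mathbf n^y_i\,\pi(dy),\qquad \mathbf n'=\sum_i\mathcal R_{\ell^i}\mathbf n_i .$$
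By (16) and invariance under $G_i$, both $\mathbf n$ and $\mathbf n'$ give mass $\asymp r^{-\kappa}$ to $\{\|w\|>r\}$.

Let $\Phi$ be a bounded continuous functional multiplied by a continuous cutoff in $\|w\|$ that vanishes near $0$. The functions $y\mapsto\mathcal R_\ell\mathbf P^y(\Phi)$ converge pointwise and are bounded by $\mathcal W(y)$. Uniform ergodicity, (14) and the ergodic theorem give
$$\sum_{j<ue^{\kappa\ell}}E_{y_j}\Phi(D_\ell R)\to u\,\mathbf n'(\Phi)\quad\text{in probability.}$$
The largest summand tends to zero in probability. These are the hypotheses of the conditional Poisson limit theorem [DR]. Therefore
$$\sum_j\delta_{(je^{-\kappa\ell},\,D_\ell R_j)}\ \Rightarrow\ \text{a Poisson process of intensity }du\otimes\mathbf n'. \tag{19}$$

Suppose $\kappa=1-\gamma$. Then $\int(\zeta\wedge1)\,d\mathbf n'=\infty$. By (19), for each $u>0$, the rescaled duration of the first $ue^{\kappa\ell}$ runs tends to infinity in probability. The probability that one of these runs exceeds $re^\ell$ is at most $Cur^{-\kappa}+o(1)$. Letting $u\downarrow0$ proves trapping.

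Suppose $\kappa<1-\gamma$. Then $\mathbf n'(\zeta>t)\asymp t^{-\alpha}$, where $\alpha=\kappa/(1-\gamma)<1$. The Poisson durations add up to a strictly increasing subordinator without drift. Concatenating the loops gives a continuous process $Y'$, whose zero set is the closed range of that subordinator. This set has Hausdorff dimension $\alpha$ [Be, Chapter III]. Define $Y$ in the same way from $\mathbf n$.

By (14), (16) and (17), for large $\ell$,
$$E\sum_{j<ue^{\kappa\ell}}\zeta(D_\ell R_j)\,1_{\{\|D_\ell R_j\|\le r\}}\le Cu\,r^{1-\gamma-\kappa}. \tag{20}$$
We finish by piecing together excursions, as in [Y]. By (19) and (20), the rescaled runs larger than a fixed $r$, among the first $ue^{\kappa\ell}$, converge jointly with their starting times and the total duration. Their limits are the corresponding loops and times of $Y'$. Outside these runs and loops, both processes have norm at most $r$.

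Letting $r\downarrow0$ and $u\to\infty$ gives $D_\ell X\Rightarrow Y'$. The process $D_\ell Y$ is built from $\mathcal R_\ell\mathbf n$, because a constant factor in the intensity does not affect the concatenation. Since $\mathcal R_\ell\mathbf n\to\mathbf n'$, the same argument gives $D_\ell Y\Rightarrow Y'$. This proves (3).

**Convergence and universality.** The invariance of $\mathbf n_i$ comes from Proposition 10. In the aperiodic case, Lemma 9 gives (4) with $\mu_i$ proportional to $e^{-\kappa u(\theta)}\nu_i(d\theta)/\bar a(\theta)$.

If $\kappa=0$, the time averages of $\psi$ converge almost everywhere in the basin of $\Lambda_i$ to its SRB measure [BR]. By Lemma 4(b), $\nu_i$ is proportional to that measure. Hence $\nu_i/\bar a$ is proportional to the SRB measure of $\phi$.

With a single dominant set, the constant in (4) is fixed by normalization if $\kappa=0$. It does not affect $Y$ if $\kappa>0$. ∎

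## 8. Collapse and oscillation

*Proof of Corollary 3.* Section 7 gives $D_\ell X\Rightarrow Y$ from every fixed starting point. Now start $X$ at $e^\ell x$.

With probability tending to one, the untested step and any fixed number of further steps follow the rescaled ODE closely, and those further steps are good. The orbit thus enters a sojourn near the incoming attractor and descends until its bad step. By (14), the position of that step is tight as $\ell\to\infty$. So the first rescaled run converges to the ODE solution up to its arrival at $0$.

One unit of time $s$ later, the positions are tight and have uniformly integrable densities. The Markov property and Egorov's theorem then give convergence of the rest of the path to $Y$. ∎

**Example B: the limit need not exist.** Let $0<\gamma<1$. On $\mathbb C$, take
$$b(z)=|z|^{\gamma-1}(1+\mathrm i\omega)z,\qquad \sigma=\operatorname{diag}(1,\eta),\qquad \omega,\eta\in(0,1].$$
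Here $\kappa=0$ and $G_1=(2\pi/\omega)\mathbb Z$. Trajectories are spirals, labelled by $\Theta=\arg z-\omega\log|z|$ modulo $2\pi$. The map $D_\ell$ adds $\omega\ell$ to the label. By (3), $X^\varepsilon$ converges if and only if the label of $Y$ is uniform. For $\eta=1$ it is uniform by symmetry.

For small $\omega$ and $\eta$ it is not. Outside the unit ball, Itô's formula shows that both $d\log|Z|-ds$ and $d\Theta$ have the form
$$O(|Z|^{-(1+\gamma)/2})\,dB+O(|Z|^{-1-\gamma})\,ds .$$
So the maximal change of $\Theta$ after $X$ first reaches radius $r$ tends to zero in probability as $r\to\infty$, uniformly in $\omega$ and $\eta$. The label of $Y$ has the law of $\lim_t\Theta(X_t)$.

Fix $r$ and let $(\omega,\eta)\to0$. Every weak limit of $X$ solves
$$dX_1=|X|^{\gamma-1}X_1\,dt+dW_1,\qquad dX_2=|X|^{\gamma-1}X_2\,dt .$$
The occupation formula gives $\int_0^t|X_1|^{\gamma-1}ds<\infty$, so $X_2\equiv0$ by Gronwall's lemma. The exit point from the ball of radius $r$ therefore concentrates at $\pm r$. Hence the label of $Y$ concentrates near $\{0,\pi\}$.

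The same planar drift thus has a zero-noise limit for isotropic noise, and has none for a suitable nondegenerate anisotropic noise.
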